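\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
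\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Prym}{Prym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hofib}{hofib}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title[Singular Hitchin fibres over the stack of bundles]{Singular fibres of the Hitchin map\\ over the stack of bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a complex semisimple group $G$, we prove that the map from an elliptic fibre of the $L$-twisted Hitchin map to the stack of $G$-bundles is a fibration in a range of homotopy degrees which grows linearly with $\deg(L)$. The range does not depend on the singularities of the cameral curve. In particular, we obtain a theorem of Segal type for Higgs fields with prescribed characteristic polynomial on a fixed bundle.
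\end{abstract}

\maketitle

\section{Introduction}

Fix a connected complex semisimple group $G$, a smooth projective complex curve $X$ of genus $g\geq 0$, and a line bundle $L$ on $X$ of degree $d$. A \emph{Higgs pair} $(E,\varphi)$ consists of a $G$-bundle $E$ and a section $\varphi$ of $\ad E\otimes L$. There are two natural maps on the stack of Higgs pairs. One is the Hitchin map \cite{hitchin}, which evaluates the invariant polynomials on $\varphi$; we write $\cM_a$ for its fibre over $a$. The other forgets $\varphi$, and restricts to
\begin{align*}
 f\colon \cM_a&\longrightarrow \Bun_G\\
 (E,\varphi)&\longmapsto E.
\end{align*}
The fibre of $f$ over $E$ is the affine variety $F(E,a)$ of Higgs fields on $E$ with invariants $a$.

It is through $f$ that the abelian geometry of $\cM_a$ is brought to bear on non-abelian moduli spaces. For vector bundles, $f$ is the direct image from the compactified Jacobian of a spectral curve, which Beauville, Narasimhan and Ramanan \cite{bnr} used to study generalized theta functions. The image and the fibres of $f$ govern the Brill--Noether theory of spectral curves (see Nollau \cite{nollau1,nollau2}). If $X=\PP^1$ and $E$ is trivial, then $F(E,a)$ is the classical isospectral variety of matrix polynomials \cite{beauville}. Over a finite field, the distribution of the sizes of the fibres of $f$ is the analogue of the Linnik--Duke problem on torus orbits (cf.\ \cite{elmv,shende-tsimerman}).

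The purpose of this paper is to determine the topology of $f$ in a stable range. We do so for all \emph{elliptic} $a$ (Definition~\ref{def:elliptic}). For $\mathrm{SL}_n$ these are the $a$ whose spectral curve is integral, with no condition on its singularities. Write $\mu(E)$ for the largest slope of a subbundle of $\ad E$, and call a map a \emph{$k$-equivalence} if it induces isomorphisms on $\pi_i$ for all $i\leq k$. The following is contained in Theorem~\ref{thm:main}.

\begin{theorem*}
There is a constant $C$, depending only on $G$, with the following property. Let $k\geq0$, let $a$ be elliptic, and let $E$ be a $G$-bundle with
\[
 \deg(L)\geq C\,(k+\mu(E)+g+1).
\]
Then the canonical map from $F(E,a)$ to the homotopy fibre of $f\colon\cM_a\to\Bun_G$ over $E$ is a $k$-equivalence. Moreover, the space of everywhere regular holomorphic Higgs fields on $E$ with invariants $a$ maps by a $k$-equivalence to the space of continuous ones.
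\end{theorem*}

Thus, in this range, the homotopy type of $F(E,a)$ does not depend on the holomorphic structure of $E$, whether $E$ is very stable, wobbly or unstable. The case $k=0$ already gives an existence and connectedness theorem. If $\deg(L)$ is large compared with the genus and the instability of a vector bundle $V$, then $V$ is the direct image of a line bundle on \emph{every} integral spectral curve of degree $\rk V$, and the Higgs fields on $V$ with that spectral curve form a connected variety (Corollary~\ref{cor:vector}). At the other end of the cohomology, we show that the top direct images $R^if_!\Z$ are locally constant. This yields a geometric counterpart of equidistribution with a power saving (Corollary~\ref{cor:periods}). A linear range is the best possible (Remark~\ref{rem:sharp}). We make no attempt to optimize $C$, and the theorem says nothing about twisting by the canonical bundle.

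The closest earlier results known to us concern rank two on $\PP^1$ and smooth spectral curves. The cohomology of the complement of the theta divisor in a hyperelliptic Jacobian was conjectured by Nakayashiki and Smirnov \cite{ns} and computed by Nakayashiki \cite{nakayashiki}. Shende and Tsimerman \cite{shende-tsimerman} computed, in a range of degrees, the cohomology of the loci of special divisors in such a Jacobian, and explained its meaning for equidistribution. These works rest on the explicit description of special divisors on a hyperelliptic curve. The comparison of holomorphic with continuous maps goes back to Segal \cite{segal}; see \cite{cjs,spheres} for projective targets. Our target is a family of affine varieties, with general member $G/T$, which degenerates over the discriminant.

Our treatment of singular curves is suggested by the description of the singular fibres in rank two given by Gothen and Oliveira \cite{go}. They use the fact that, although the compactified Jacobian need not map to the Jacobian of the normalized curve, Cook's space of parabolic modules does. For general $G$, the normalized closures of the strata of $\cM_a$ will play that role.

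The proof has two parts. The first shows that $f$ is a stratified submersion outside a subset whose codimension is linear in $d$. This is not enough, because $f$ is not proper. In the second part we frame the bundles at a point of $X$. The framed strata carry proper pluriharmonic maps to $\R^r$, and a Lefschetz argument on their level sets shows that the fibres of $f$ do not change along lines of Hecke modifications. These lines connect each component of $\Bun_G$.

The paper is arranged as follows. Section~\ref{sec:pairs} collects background on Higgs pairs. The dimension estimates are proved in Section~\ref{sec:loci}, and Section~\ref{sec:topology} contains some topological lemmas. In Section~\ref{sec:stratum} we study $f$ on a single stratum. The strata are assembled in Section~\ref{sec:main}, where we prove the main theorem and its corollaries.

\section{Higgs pairs and the cameral curve}\label{sec:pairs}

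\subsection{The Hitchin map}

Let $T\subset G$ be a maximal torus, with Lie algebra $\ft\subset\fg$, Weyl group $W$ and root system $\Phi$. Put $r=\dim T>0$ and $N=\dim G$, and denote the Killing form by $\langle\,,\rangle$. Let $\chi=(\chi_1,\dots,\chi_r)\colon\fg\to\C^r$ be given by homogeneous generators of the invariant polynomials, of degrees $d_i$. Thus $\sum(d_i-1)=|\Phi|/2$. The Hitchin map sends $(E,\varphi)$ to
\[
 \chi(\varphi)\in A=\bigoplus_i H^0(X,L^{d_i}).
\]
We write $K$ for the canonical bundle of $X$, and $\mu_{\max}$, $\mu_{\min}$ for the extreme Harder--Narasimhan slopes of a vector bundle. Recall that these are additive for tensor products.

The \emph{cameral curve} of $a\in A$ is the $W$-cover of $X$ defined by $\chi=a$ in the total space of $\ft\otimes L$.

\begin{definition}\label{def:elliptic}
The point $a$ is \emph{elliptic} if its cameral curve is generically \'etale over $X$ and the monodromy group $W_a\subset W$ fixes no non-zero vector of $\ft$.
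\end{definition}

\begin{assumption}
From now on $a$ is elliptic and $d>2g$.
\end{assumption}

For $(E,\varphi)\in\cM_a$, the centralizer of $\varphi$ at the geometric generic point of $X$ is a Cartan subalgebra. When we speak of root spaces in $\ad E$, we refer to this subalgebra.

\begin{lemma}\label{lem:roots}
Let $\Theta\subset\Phi$ be a non-empty closed set of roots with $\Theta\cap-\Theta=\emptyset$. Then the sum of the root spaces of $\Theta$ is not the geometric generic fibre of a subbundle of $\ad E$.
\end{lemma}

\begin{proof}
Otherwise $\Theta$ is stable under $W_a$. It lies in a system of positive roots \cite[VI.1.7]{bourbaki}, so the sum of its elements is a non-zero invariant vector.
\end{proof}

In particular $\varphi$ preserves no reduction of $E$ to a proper parabolic subgroup, and all points of $\cM_a$ are stable. Hence $\cM_a$ is a Deligne--Mumford stack of finite type with a projective coarse moduli space (see \cite[II.4]{faltings}, \cite[\S6.1]{ngo} and \cite[\S2.8]{schmitt}). Put
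\[
 \delta=\tfrac12|\Phi|\,d+r(g-1),\qquad
 \delta_0=\delta-N(g-1)=|\Phi|\bigl(\tfrac d2+1-g\bigr).
\]
Locally on $\Bun_G$, represent $R\Gamma(X,\ad E\otimes L)$ by a map of vector bundles $\cV_0\to\cV_1$. Then $\cM_a$ is defined in the smooth stack $\cV_0$ by $\rk\cV_1+\dim A$ equations. By Riemann--Roch its expected dimension is $\delta$, and that of $F(E,a)$ is $\delta_0$.

\subsection{The Prym group}\label{sec:prym}

We use Ng\^o's regular centralizer \cite[\S\S2.1, 4.3, 4.13]{ngo}. This is a smooth commutative group scheme $J$ on $X$, depending only on $a$, with Lie algebra $\fj=\bigoplus_iL^{1-d_i}$. For every $(E,\varphi)\in\cM_a$ it maps canonically to the group scheme of automorphisms of $(E,\varphi)$. This map is an isomorphism wherever $\varphi$ is regular, and its derivative $\fj\to\ad E$ is given by the gradients of the $\chi_i$ at $\varphi$. So $J$-torsors act on $\cM_a$ by twisting.

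Fix a point $x\in X$ over which the cameral curve is \'etale, and a lift $\gamma$ of $a$ to a section of $\ft\otimes L$ over the formal disc at $x$. Let $\tM\to\cM_a$ be the $T$-bundle of trivializations of $E_x$ which take $\varphi(x)$ to $\gamma(x)$. A finite order automorphism of $E$ which is trivial at $x$ is trivial, so $\tM$ has no stabilizers. It is affine over the coarse space of $\cM_a$, and hence quasi-projective.

Let $P$ be the identity component of the group of $J$-torsors trivialized at $x$. This commutative algebraic group acts on $\tM$, and
\[
 \Lie P=H^1(X,\fj(-x)).
\]
Changing the trivialization gives a homomorphism $T\to P$ with finite kernel, through which $T$ acts on $\tM$.

\subsection{The root bundle}

For $(E,\varphi)\in\cM_a$, let $\fz\subset\ad E$ be the kernel of $\ad\varphi$ and let $\cR=\fz^\perp$. The subbundle $\cR$ is generically the sum of all the root spaces, and $\cR\otimes L$ is the kernel of the differential $d\chi$ at $\varphi$. In particular
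\begin{equation}\label{eq:tangent}
 T_\varphi F(E,a)=H^0(X,\cR\otimes L).
\end{equation}
Let $e=\sum_ye_y$ be the length of $\fz/\fj$. Here $e_y$ is the order of vanishing at $y\in X$ of the ideal of $r\times r$ minors of $d\chi$ along $\varphi$. The number $e$ is constant on $P$-orbits, and it vanishes exactly when $\varphi$ is everywhere regular. Since $\cR^*=\ad E/\fz$, we have $\deg\cR=\deg\fz=e-|\Phi|d/2$. It follows that
\begin{equation}\label{eq:euler}
 h^0(\cR\otimes L)-h^1(\cR\otimes L)=\delta_0+e,
\end{equation}
and that the injection
\begin{equation}\label{eq:adphi}
 \ad\varphi\colon\cR^*\longrightarrow\cR\otimes L
\end{equation}
has cokernel of length $2e$.

\section{Degeneracy loci in the fibre of the Hitchin map}\label{sec:loci}

The estimates of this section are uniform in $a$.

\subsection{Irregular Higgs fields}

\begin{lemma}\label{lem:jets}
There is $\eta>0$, depending only on $G$, with the following property. Let $b\in\C[[t]]^r$ and $n\geq\max\{e,1\}$. Suppose that a constructible subset of $\fg[t]/t^n$ consists of truncations of arcs $\xi\in\fg[[t]]$ with $\chi(\xi)=b$, along which the ideal of $r\times r$ minors of $d\chi$ has order $e$. Then its dimension is at most $|\Phi|n-(1+\eta)e$.
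\end{lemma}

\begin{proof}
For $l\geq\max\{e,1\}$, let $Z_l(b)$ be the set of $\xi\in\fg[t]/t^l$ such that $\chi(\xi)\equiv b$ modulo $t^l$ and the minors vanish modulo $t^e$. We first show that
\begin{equation}\label{eq:contact}
 \dim Z_l(b)\leq|\Phi|\,l-\eta e.
\end{equation}
The nilpotent cone $\mathcal N\subset\fg$ is a normal complete intersection of codimension $r$ with rational, hence canonical, singularities. Let $\mathcal N'\subset\mathcal N$ be the subscheme defined by the minors, and choose $\eta>0$ such that $(\mathcal N,\eta\mathcal N')$ is log canonical. By the inversion of adjunction of Ein and Musta\c{t}\u{a} \cite[Corollary~3.2]{em}, the pair $(\fg,r\mathcal N+\eta\mathcal N')$ is log canonical. Therefore the arcs having contact at least $l$ with $\mathcal N$ and at least $e$ with $\mathcal N'$ have codimension at least $rl+\eta e$ \cite[Theorem~3.1]{em}. This is \eqref{eq:contact} for $b=0$. The condition on the minors defines a closed cone in $\fg[t]/t^l$, and $\chi$ is homogeneous with positive weights. So the general case follows from the semicontinuity of fibre dimension at the origin.

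Now let $\xi$ be an arc as in the statement. We have
\[
 \chi(\xi+t^nv)\equiv b+t^n\,d\chi_\xi(v)\pmod{t^{n+e}}.
\]
The cokernel of $d\chi_\xi$ has length $e$, so its kernel modulo $t^e$ has dimension $(|\Phi|+1)e$. Hence the fibre of $Z_{n+e}(b)\to\fg[t]/t^n$ over the truncation of $\xi$ has at least this dimension. The lemma follows from \eqref{eq:contact} with $l=n+e$.
\end{proof}

\begin{proposition}\label{prop:irregular}
The locus in $\cM_a$ with a given value of $e$ has dimension at most $\delta-\eta e$. In particular, $\cM_a$ is a local complete intersection of pure dimension $\delta$.
\end{proposition}

\begin{proof}
Let $Z$ be the locus where each $e_y$ has a given value. Let $D=n\sum y$, where $y$ runs through the branch points of the cameral curve and $n$ is large. The points of $Z$ together with a trivialization of $E$ over $D$ form a space of dimension $\dim Z+N\deg D$. Map this space to jets by taking $\varphi|_D$. By Lemma~\ref{lem:jets}, the image has dimension at most $|\Phi|\deg D-(1+\eta)e$.

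The first order deformations which preserve $a$ and $\varphi|_D$ are given by $\mathbb H^1$ of the complex
\[
 \ad\varphi\colon\ad E(-D)\longrightarrow\cR\otimes L(-D).
\]
Its $\mathbb H^0$ vanishes because $\Aut(E,\varphi)$ is finite, and its $\mathbb H^2$ vanishes because the cokernel is torsion. By \eqref{eq:euler}, $\dim\mathbb H^1=\delta+e+r\deg D$, and this bounds the dimension of the fibres. Adding the two bounds gives $\dim Z\leq\delta-\eta e$. So $\cM_a$ has its expected dimension.
\end{proof}

\subsection{Harder--Narasimhan filtrations}

\begin{lemma}\label{lem:rank}
If $u\colon\cV\to\cV'$ is a non-zero map of vector bundles on $X$, then $H^0(u)$ has rank at least $\mu_{\min}(\cV)-2g$.
\end{lemma}

\begin{proof}
Choose $y$ with $u(y)\neq0$. For $0\leq j\leq\mu_{\min}(\cV)-2g$ the bundle $\cV(-jy)$ is globally generated. So $\cV$ has a section whose image vanishes to order exactly $j$ at $y$.
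\end{proof}

The next lemma is a variant of the Grauert--M\"ulich argument.

\begin{lemma}\label{lem:gm}
Let $Z$ be an irreducible subvariety of codimension at most $c$ in a $P$-orbit in $\tM$. Let $\cV$ be either $\ad E$ or $\cR$ at a general point of $Z$. If $\cW$ is a term of the Harder--Narasimhan filtration of $\cV$ with
\[
 \mu_{\min}(\cW)-\mu_{\max}(\cV/\cW)>c+2,
\]
then $[\fj,\cW]\subset\cW$.
\end{lemma}

\begin{proof}
Replace $Z$ by a component of its preimage in $P$. Over $P$ the bundles $\cV$ form a family, obtained by twisting a single bundle by the universal $J$-torsor. Its Kodaira--Spencer map is the surjection $\Lie P\to H^1(\fj)$ followed by $\ad\colon H^1(\fj)\to H^1(\End\cV)$. Over a dense smooth open subset of $Z$ the subbundles $\cW$ form a family too. Hence
\[
 H^1(\fj)\longrightarrow H^1(\Hom(\cW,\cV/\cW))
\]
kills the image of the tangent space of $Z$, and so has rank at most $c$. Its Serre dual is the map on $H^0$ induced by $\Hom(\cV/\cW,\cW)\otimes K\to\fj^*\otimes K$. The source has $\mu_{\min}>c+2g$, so this map of bundles is zero by Lemma~\ref{lem:rank}.
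\end{proof}

\begin{proposition}\label{prop:slopes}
Let $c\geq0$ be an integer and let $s\geq c+2$. The following loci have codimension greater than $c$ in $\cM_a$:
\begin{enumerate}
\item the locus where $\mu(E)>N(c+2)$;
\item the locus where $\mu_{\max}(\cR)\geq-s$ and $d-2e>2\cdot3^{|\Phi|}s$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that a constructible set $Z\subset\tM$ meets every $P$-orbit in codimension greater than $c$. Computing the dimension of $\{(p,y)\in P\times\tM\mid py\in Z\}$ in two ways shows that $Z$ has codimension greater than $c$. It is therefore enough to show that neither condition can hold at a point where the conclusion of Lemma~\ref{lem:gm} is valid.

(1) The bundle $\ad E$ has degree $0$ and at most $N$ slopes. So it has a Harder--Narasimhan term $\cW\neq0$ with $\mu_{\min}(\cW)>0$ to which Lemma~\ref{lem:gm} applies. Comparing slopes, we see that $\cW$ is closed under the bracket, is isotropic for the Killing form, and consists of nilpotent elements. Being stable under $\fj$, it is generically the sum of the root spaces of a closed set $\Theta$ with $\Theta\cap-\Theta=\emptyset$. This contradicts Lemma~\ref{lem:roots}.

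(2) The bundle $\cR$ has at most $|\Phi|$ slopes. So for some $t=3^js$ with $0\leq j\leq|\Phi|$, it has no slope in $[-3t,-t)$. Let $\cW\neq0$ be the Harder--Narasimhan term comprising the slopes $\geq-t$. Either $\cW=\cR$ or Lemma~\ref{lem:gm} applies. In both cases $\cW$ is generically the sum of the root spaces of a non-empty set $\Theta$.

Inverting \eqref{eq:adphi} gives a pairing $\cR\otimes\cR\to L^{-1}(D_0)$, with $D_0$ effective of degree $2e$, which pairs opposite root spaces non-trivially. Since $-2t>2e-d$, it vanishes on $\cW\otimes\cW$. Hence $\Theta\cap-\Theta=\emptyset$, and so the bracket maps $\cW\otimes\cW$ into $\cR$. As $\mu_{\min}(\cW\otimes\cW)\geq-2t$, the image lies in $\cW$. Thus $\Theta$ is closed, again contradicting Lemma~\ref{lem:roots}.
\end{proof}

\subsection{The non-transversal locus}

For a subspace $V\subset H^1(\fj(-2x))$, let $\Sigma_V\subset\cM_a$ be the closed locus where $V\to H^1(\ad E(-2x))$ is not surjective.

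\begin{proposition}\label{prop:transversal}
There is a constant $C_0$, depending only on $G$, such that the following holds. If $\kappa\geq g+2$ is an integer, $d\geq C_0\kappa$, and $V$ has codimension at most $r$, then $\dim\Sigma_V\leq\delta-\kappa$.
\end{proposition}

\begin{proof}
Let $s=C_1\kappa$, where $C_1\geq2$ will be chosen below in terms of $G$. Take $C_0$ large in terms of $C_1$ and $G$. By Propositions~\ref{prop:irregular} and~\ref{prop:slopes}, it suffices to bound the dimension of the part $Z\subset\Sigma_V$ where
\[
 e\leq\kappa/\eta,\qquad\mu(E)\leq2N\kappa,\qquad\mu_{\max}(\cR)<-s.
\]
On $Z$ we have $\mu_{\min}(\cR\otimes L)\geq\mu_{\min}(\cR^*)>s$, by \eqref{eq:adphi}. So \eqref{eq:euler} gives $h^0(\cR\otimes L)=\delta_0+e$. We shall also use the elementary bound
\begin{equation}\label{eq:h1}
 h^1(\ad E(-2x))=h^0(\ad E\otimes K(2x))\leq N(\mu(E)+2g+1).
\end{equation}

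By Serre duality, for each $(E,\varphi)\in Z$ there is a non-zero $\psi\in H^0(\ad E\otimes K(2x))$ such that $\omega=\langle\psi,\cdot\rangle|_{\fj}$ lies in the annihilator $V^\perp\subset H^0(\fj^*\otimes K(2x))$. Note that $\omega$ determines $\langle\psi,\varphi\rangle$. Indeed, $\varphi$ is the gradient of a quadratic invariant, and hence the image of a fixed section of $\fj\otimes L$.

Fix $(E,\psi,\omega)$, and divide the corresponding fields $\varphi$ into two sets according to whether $[\psi,\varphi]$ vanishes. By \eqref{eq:tangent}, a tangent vector to either set is a section $v$ of $\cR\otimes L$. On the first set it satisfies $[\psi,v]=0$. On the second it satisfies $\langle\psi,v\rangle=0$. In both cases the condition is given by a non-zero bundle map on $\cR\otimes L$: in the first because $\psi$ is generically a non-zero element of the Cartan subalgebra, and in the second because $\psi$ does not take values in $\fz=\cR^\perp$. By Lemma~\ref{lem:rank}, both sets have dimension at most $\delta_0+\kappa/\eta-s+2g$.

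By \eqref{eq:h1}, the triples $(E,\psi,\omega)$ form a stack of dimension at most $N(g-1)+N(2N\kappa+2g+1)+r$. Therefore
\[
 \dim Z\leq\delta-s+\kappa/\eta+2g+N(2N\kappa+2g+1)+r,
\]
which is at most $\delta-\kappa$ for $C_1$ large.
\end{proof}

\section{Fibrations in a range of degrees}\label{sec:topology}

A map is \emph{$k$-connected} if it is bijective on $\pi_i$ for $i<k$ and surjective on $\pi_k$. So a $k$-equivalence is $k$-connected, and a $(k+1)$-connected map is a $k$-equivalence. We shall often use that $k$-equivalences have the two out of three property. Given a map $Y\to B$ and a subset $\Omega\subset B$, we write $Y_\Omega$ for the preimage of $\Omega$.

\begin{definition}
A continuous map $Y\to B$ to a manifold is a \emph{$k$-fibration} if $B$ has a basis of contractible open sets $\Omega$ such that $Y_b\to Y_\Omega$ is a $k$-equivalence for all $b\in\Omega$.
\end{definition}

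\begin{lemma}\label{lem:local-global}
\begin{enumerate}
\item If $Y\to B$ is a $k$-fibration, then each fibre maps to the homotopy fibre by a $k$-equivalence. In particular, $Y_b\to Y_\Omega$ is a $k$-equivalence for every contractible open $\Omega\ni b$.
\item A map $Y'\to Y$ over $B$ is a $k$-equivalence if it is one over each member of a basis of $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Omega$ runs through a basis, ordered by inclusion, then $\hocolim Y_\Omega\to Y$ is a weak equivalence \cite[Proposition~4.6]{di}. The $k$-equivalences are the maps inverted by the Postnikov truncation $\tau=\tau_{\leq k}$, so they are preserved by homotopy colimits. This proves (2).

In (1), the nerve of the given basis is weakly equivalent to $B$, and all maps in the diagram $\tau Y_\Omega$ are weak equivalences. By the lemma used to prove Quillen's Theorem~B \cite[\S1]{quillen}, the homotopy fibre of $\hocolim\tau Y_\Omega$ over the nerve is $\tau Y_\Omega$. The map $\hocolim Y_\Omega\to\hocolim\tau Y_\Omega$ is $(k+1)$-connected, and hence so is the induced map of homotopy fibres. The claim follows.
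\end{proof}

By (1), being a $k$-fibration is preserved and detected by pull-back along a surjective submersion. So the notion makes sense for representable maps to a smooth stack. Homotopy types of stacks are understood as in \cite{noohi}. The stacks we use are increasing unions of quotients of varieties by linear groups, and the homotopy type of such a quotient is the Borel construction.

\begin{lemma}\label{lem:gluing}
Let $Y$ be a Whitney stratified subset of a manifold, and let $Y'$ be a fibre of a smooth map $q\colon Y\to D$ which is a submersion on each stratum. If $S\cap Y'\to S$ is $k$-connected for every stratum $S$, then $Y'\to Y$ is $k$-connected.
\end{lemma}

\begin{proof}
Let $S$ be the union of the strata of lowest dimension. By Thom--Mather theory \cite{mather}, it has an open neighbourhood $O$ with a retraction $O\to S$ which commutes with $q$, and for which $O$ and $O\setminus S$ are fibre bundles over $S$. The inclusions $O\cap Y'\to O$ and $(O\setminus S)\cap Y'\to O\setminus S$ are pull-backs of $S\cap Y'\to S$, so they are $k$-connected. So is $Y'\setminus S\to Y\setminus S$, by induction on the number of dimensions of strata. Now apply the gluing theorem \cite[Theorem~6.7.9]{tomdieck} to the cover $Y=O\cup(Y\setminus S)$.
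\end{proof}

\begin{lemma}\label{lem:parameters}
Let $Y\to B\times D$ be a semialgebraic submersion of semialgebraic manifolds, and let $t\in D$. If $Y_{(b,t)}\to Y_{b\times D}$ is $k$-connected for all $b\in B$, then $Y_{\Omega\times t}\to Y_{\Omega\times D}$ is $k$-connected for every open $\Omega\subset B$.
\end{lemma}

\begin{proof}
By Hardt's theorem \cite{hardt}, $B$ has a Whitney stratification over whose strata the pair $(Y,Y_{B\times t})$ is topologically trivial. Stratify $Y_{\Omega\times D}$ by the preimages of these strata, and apply Lemma~\ref{lem:gluing} to the projection to $D$.
\end{proof}

Finally, a local complete intersection has rectified homotopical depth equal to its dimension (Hamm and L\^e \cite{hamm-le}). We use this in the following form.

\begin{lemma}\label{lem:depth}
If $Y$ is a local complete intersection of pure dimension and $Z\subset Y$ is a closed subvariety of codimension at least $k+1$, then $Y\setminus Z\to Y$ is $k$-connected.\qed
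\end{lemma}

\section{The forgetful map on a stratum}\label{sec:stratum}

Fix an integer $k\geq0$ and a real number $m\geq0$, and set
\begin{equation}\label{eq:constants}
 m_0=\lceil m\rceil+N(k+3),\qquad\kappa=N(m_0+2g+1)+2k+5.
\end{equation}
Let $\cU\subset\Bun_G$ be the open substack, of finite type, where $\mu(E)\leq m_0$.

\begin{assumption}\label{ass:degree}
We have $d\geq C_0\kappa$ and $\delta\geq\kappa$.
\end{assumption}

This holds if $d\geq C(k+m+g+1)$, for a suitable $C$ depending only on $G$.

\subsection{Stratification of the fibre}\label{sec:strata}

Choose a $P$-invariant algebraic Whitney stratification of $\tM$ with connected strata, such that $e$ and the stabilizer in $T$ are constant on each stratum. For a stratum $S$, let $\widehat S$ be the normalization of its closure. The group $P$ acts on $\widehat S$, and the quotient $\widehat S/T$ is a normal projective variety.

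\begin{lemma}\label{lem:nu}
There is a proper map $\nu\colon\widehat S\to\R^r$ which is locally the real part of a holomorphic map $\tilde\nu$ to $\C^r$, and which has the following property. For $\xi\in\Lie P$, the derivative of $\tilde\nu$ along $\xi$ is a constant $\ell(\xi)$, and $\ell\colon\Lie P\to\C^r$ restricts to an isomorphism on $\ft$.
\end{lemma}

\begin{proof}
Consider a map from a smooth projective curve $\Gamma$ to $\cM_a$. Each point of the \'etale part of the cameral curve defines a $T$-bundle on $\Gamma$, as in Section~\ref{sec:prym}. Its degree is a cocharacter of $T$, which depends on the point in a locally constant and $W$-equivariant way. It is therefore fixed by $W_a$, and so it is zero.

It follows that sufficiently divisible characters of $T$ define numerically trivial line bundles on $\widehat S/T$. Passing to multiples, we find independent characters $\lambda_1,\dots,\lambda_r$ whose line bundles are algebraically trivial. Since $\widehat S/T$ is normal and projective, these are pulled back from topologically trivial line bundles on an abelian variety. So they have flat hermitian metrics. The logarithms of the norms of their tautological trivializations on $\widehat S$ give, with suitable signs, a map $\nu$ which is locally the real part of a holomorphic map and satisfies
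\[
 \nu(ty)=\nu(y)+(\log|\lambda_i(t)|)_i\qquad(t\in T).
\]
As $\widehat S$ is the union of the $T$-translates of a compact set, this formula shows that $\nu$ is proper. The derivative of $\tilde\nu$ along $\xi$ is globally defined, holomorphic and $T$-invariant, so it is constant. On $\ft$ it equals $(d\lambda_i)_i$.
\end{proof}

Let $V_S\subset H^1(\fj(-2x))$ be the preimage of $\ker\ell$, which has codimension $r$. Define
\[
 \Sigma=\bigcup_S\Sigma_{V_S}\subset\cM_a.
\]
By Proposition~\ref{prop:transversal}, $\dim\Sigma\leq\delta-\kappa$. Let $S^\circ\subset S$ be the complement of the preimage of $\Sigma$, and let $\cS=[S^\circ/T]$. This is a smooth locally closed substack of $\cM_a$.

Let $\cO_x$ be the completed local ring at $x$, and let $I\subset G(\cO_x)$ be the Iwahori subgroup defined by a Borel subgroup containing $T$. Let $Q\supset I$ be a parahoric subgroup of the loop group, with pro-unipotent radical $Q^+\subset I$ and reductive quotient $H=Q/Q^+$. We denote by $\Bun_Q$, $\Bun_I$ and $\Bun_{Q^+}$ the stacks of bundles with the corresponding level structures at $x$. The group $H$ acts on $\Bun_{Q^+}$ on the right.

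A point of $\tM$ determines a trivialization of $E$ over $\cO_x$ which takes $\varphi$ to $\gamma$, up to the kernel of $T(\cO_x)\to T$. This kernel lies in $Q^+$, so we obtain a $T$-equivariant map
\[
 f^+\colon\tM\longrightarrow\Bun_{Q^+}.
\]
It induces a lift $\cM_a\to\Bun_I$ of $f$ which is independent of $Q$.

The group $Q^+$ contains the congruence subgroup of level $2x$, so the tangent spaces of $\Bun_{Q^+}$ are quotients of $H^1(\ad E(-2x))$. Hence, away from $\Sigma$, the vector fields in $\ker\ell$ span the tangent space of $\Bun_{Q^+}$. They preserve $\nu$, whereas $\ft$ maps onto the tangent space of $\R^r$. We have proved the following.

\begin{lemma}\label{lem:submersion}
Away from the preimage of $\Sigma$, the map $(f^+,\nu)\colon\widehat S\to\Bun_{Q^+}\times\R^r$ is a submersion on every smooth $P$-invariant subvariety. In particular, $\cS$ is smooth over $\Bun_I$ and over $\Bun_G$.\qed
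\end{lemma}

\subsection{Changing the level structure}

In the rest of this section $S$ is a stratum of codimension at most $k+1$. The Morse theory in the next proof follows the usual approach to Lefschetz theorems for open varieties, due to Hamm and to Goresky and MacPherson (see \cite{gm}).

\begin{proposition}\label{prop:lefschetz}
Let $\bE$ be a point of $\Bun_{Q^+}$ lying over $\cU$, and let $B\subset H$ be a smooth locally closed subvariety. Then the pull-back of $f^+\colon S^\circ\to\Bun_{Q^+}$ along the map $B\to\Bun_{Q^+}$, $h\mapsto\bE h$, is a $(k+2)$-fibration.
\end{proposition}

\begin{proof}
The pull-back is a principal bundle over
\[
 Y=\{(y,h)\in S^\circ\times B\mid f^+(y)h^{-1}\cong\bE\}
\]
with group $\Aut(\bE)$. This group is unipotent, hence contractible, so we may work with $Y$. Let $\overline Y\subset\widehat S\times B$ be the closed set where $f^+(y)h^{-1}$ lies in the closure of the point $\bE$. Then $Y$ is open in $\overline Y$, and
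\[
 u\colon\overline Y\longrightarrow\R^r\times B,\qquad u(y,h)=(\nu(y),h),
\]
is proper. We shall prove that $u|_Y$ is a $(k+2)$-fibration. This suffices. Indeed, applying it to $B$ and to $\{h\}$, Lemma~\ref{lem:local-global} shows that $Y_{(0,h)}$ maps by $(k+2)$-equivalences both to $Y_{\R^r\times h}$ and to $Y_{\R^r\times\Omega}$, for every contractible open $\Omega\ni h$.

\subsubsection*{Step 1: a neighbourhood of a linear section}
A projective embedding of the coarse space of $\cM_a$ gives an affine morphism $z\colon\widehat S\to\PP^n$. Put $c=\delta-\kappa+1$, and choose linear forms $z_1,\dots,z_c$ with no common zero on the image of $\Sigma$. The function
\[
 \rho=\frac{|z_1|^2+\dots+|z_c|^2}{|z|^2}
\]
is bounded below by some $\rho_0>0$ over $\Sigma$.

Choose a $P$-invariant Whitney stratification of $\widehat S$ with open stratum $S$. The image of $\widehat S\times B$ and the point $\bE$ lie in an open substack of $\Bun_{Q^+}$ which is the quotient of a smooth variety by a linear group. There $\bE$ corresponds to an orbit, and we choose an invariant Whitney stratification of the closure of this orbit. By Lemma~\ref{lem:submersion}, the map
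\[
 (y,h)\longmapsto\bigl(f^+(y)h^{-1},\nu(y),h\bigr)
\]
is a submersion on the strata of $\widehat S\times B$ in the region $\rho<\rho_0$. So the two stratifications induce a Whitney stratification of $\overline Y\cap\{\rho<\rho_0\}$. The map $u$ is a submersion on each of its strata, and $Y\cap\{\rho<\rho_0\}$ is a union of strata.

Fix $t_0\in\R^r\times B$. By Sard's theorem there is $\varepsilon\in(0,\rho_0)$ which is a regular value of $\rho$ on all strata of the fibre over $t_0$. By properness and Whitney's condition (a), the same is true over a neighbourhood of $t_0$. Thom's first isotopy lemma, applied to $\overline Y\cap\{\rho\leq\varepsilon\}$, shows that
\[
 Y^\varepsilon=Y\cap\{\rho\leq\varepsilon\}
\]
is a trivial fibre bundle over a small ball $\Omega_0\ni t_0$. It remains to show that $Y^\varepsilon_\Omega\to Y_\Omega$ is a $(k+2)$-equivalence whenever $\Omega$ is a point or a relatively compact open ball in $\Omega_0$.

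\subsubsection*{Step 2: an exhaustion function}
The line bundle $z^*\cO(1)$ is ample on $\widehat S\times B$. So for some $l>0$ there are finitely many sections $s_j$ of $z^*\cO(l)$ whose common zero locus is $\overline Y\setminus Y$. Let $\beta\colon\Omega\to\R$ be smooth, proper and bounded below. On the manifold with boundary $Y_\Omega\cap\{\rho\geq\varepsilon\}$, consider
\begin{align*}
 \Psi&=(l+1)\log\rho-\log\frac{\sum|s_j|^2}{|z|^{2l}}+\beta\circ u\\
 &=(l+1)\log\sum_{i\leq c}|z_i|^2-\log|z|^2-\log\sum|s_j|^2+\beta\circ u.
\end{align*}
The first expression and the properness of $u$ show that $\Psi$ is proper and bounded below.

The manifold $Y_\Omega$ is foliated by the level sets of the local holomorphic submersions $(\tilde\nu,h)$. The codimension of the point $\bE$ is the dimension of the tangent space of $\Bun_{Q^+}$ at $\bE$. So, by \eqref{eq:h1}, the leaves are complex manifolds of dimension at least
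\[
 \dim S-r-N(m_0+2g+1)\geq\delta-k-1-N(m_0+2g+1).
\]
At a point with $\rho\geq\varepsilon$, let $\Xi$ be the kernel of the differential of $[z_1:\dots:z_c]$ on the tangent space to the leaf. It has codimension at most $c-1=\delta-\kappa$. By \eqref{eq:constants},
\[
 \dim_\C\Xi\geq k+4.
\]
The kernel of $dz$ on $S$ is $\ft$, on which $d\tilde\nu$ is injective, so $z$ is an immersion on the leaves. Thus on $\Xi$ the Levi form of $\log|z|^2$ is positive definite. That of $\log\sum|s_j|^2$ is non-negative, and those of $\log\sum_{i\leq c}|z_i|^2$ and $\beta\circ u$ vanish. Hence $\log\rho$ and $\Psi$ both have negative definite Levi form on $\Xi$.

\subsubsection*{Step 3: the indices}
Perturb $\Psi$ slightly in the fine $C^2$ topology, keeping these properties, so that $\Psi$ and its restriction to the boundary are Morse functions and $d\Psi\neq0$ along the boundary. By Morse theory relative to the boundary (see e.g.\ \cite{laudenbach}), $Y_\Omega$ is obtained from $Y^\varepsilon_\Omega$, up to homotopy, by attaching cells of two kinds:
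\begin{itemize}
\item a cell of dimension $i$ for each interior critical point of index $i$;
\item a cell of dimension $i+1$ for each critical point of $\Psi|_{\rho=\varepsilon}$ of index $i$ at which $\Psi$ decreases towards the interior.
\end{itemize}
In both cases the point is critical for $\Psi+\lambda\log\rho$ for some $\lambda\geq0$. This function has negative definite Levi form on $\Xi$, so its Hessian is not positive semidefinite on any complex line in $\Xi$. The Hessian therefore has index at least $\dim_\C\Xi$, and restricting it to the boundary lowers the index by at most one. So all the cells have dimension at least $k+4$, and $Y^\varepsilon_\Omega\to Y_\Omega$ is a $(k+2)$-equivalence.
\end{proof}

\subsection{Hecke modifications}

Let $\cU_I\subset\Bun_I$ be the preimage of $\cU$. The fibres of $\Bun_I\to\Bun_Q$ are copies of the flag variety $Q/I$ of $H$. We call them \emph{Hecke fibres}.

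\begin{lemma}\label{lem:hecke}
The pull-back of $\cS\to\Bun_I$ to a Hecke fibre through a point of $\cU_I$ is a $(k+2)$-fibration.
\end{lemma}

\begin{proof}
Lift the point to $\bE\in\Bun_{Q^+}$. Write $I/Q^+=TU$ with $U$ unipotent, and let $D\subset H$ be a left translate of the opposite unipotent subgroup. Such sets $D$ give an open cover of $Q/I$. Since $\cS=[S^\circ/T]$ and $\Bun_I=[\Bun_{Q^+}/TU]$, we have
\[
 \cS\times_{\Bun_I}D=S^\circ\times_{\Bun_{Q^+}}DU.
\]
Call this space $Y$, regarded over $DU$. Let $D'\subset D$ be a contractible open set and let $h\in D'$. Apply Proposition~\ref{prop:lefschetz} with $B=hU$ and with $B=DU$. As $U$ is contractible, $Y_h\to Y_{hU}$ and $Y_h\to Y_{D'U}$ are $(k+2)$-equivalences. Hence so is $Y_{hU}\to Y_{D'U}$.
\end{proof}

\begin{theorem}\label{thm:stratum}
The map $\cS\to\Bun_G$ is a $(k+1)$-fibration over $\cU$.
\end{theorem}

\begin{proof}
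In this proof, ``equivalence'' means $(k+1)$-equivalence. Let $\cU'\subset\cU_I$ be the largest analytic open subset over which $\cS\to\Bun_I$ is a $(k+1)$-fibration. A morphism of varieties is a topological fibre bundle over a dense Zariski open set \cite[Corollaire~5.1]{verdier}, so $\cU'$ contains such a set.

We claim that if a Hecke fibre meets $\cU'$, then its intersection with $\cU_I$ lies in $\cU'$. Take a smooth chart $B\to\Bun_{Q^+}$ lying over $\cU$, and let $D$ be as in Lemma~\ref{lem:hecke}. Any two points of $Q/I$ lie in some such $D$. The action map $B\times D\to\Bun_I$ is smooth; let $Y\to B\times D$ be the pull-back of $\cS$. Let $D'$ be either $D$ or a ball in $D$, and let $t\in D'$. By Lemmas~\ref{lem:hecke} and~\ref{lem:parameters}, the maps
\[
 Y_{(b,t)}\longrightarrow Y_{b\times D'},\qquad Y_{\Omega\times t}\longrightarrow Y_{\Omega\times D'}
\]
are equivalences for all $b\in B$ and all open $\Omega\subset B$. Consequently, for $b\in\Omega$, the map $Y_{(b,t)}\to Y_{\Omega\times D'}$ is an equivalence if and only if $Y_{b\times D}\to Y_{\Omega\times D}$ is one. The last condition involves neither $t$ nor $D'$, which proves the claim.

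Let $Z$ be the Zariski closure of $\cU_I\setminus\cU'$ in $\Bun_I$. It is nowhere dense. For each $Q$, the points whose Hecke fibre is contained in $Z$ form a Zariski closed set. By the claim and the irreducibility of $Q/I$, this set contains $\cU_I\setminus\cU'$, so it equals $Z$. Thus $Z$ is a union of Hecke fibres for every $Q$. By the uniformization theorem \cite{ds}, each connected component of $\Bun_I$ is the image of a connected component of the affine flag variety. By the Bruhat decomposition, any two of its points are joined by a chain of Hecke fibres. So $Z$ is a union of connected components, and is therefore empty. We conclude that $\cU'=\cU_I$.

Finally take $Q=G(\cO_x)$ and a chart $B$ as above. Then $Y=\cS\times_{\Bun_G}B$ is a $(k+1)$-fibration over $B\times Q/I$. Let $\Omega\subset B$ be a contractible open set and let $b\in\Omega$. By Lemma~\ref{lem:hecke} and two out of three, $Y_{b\times D'}\to Y_{\Omega\times D'}$ is an equivalence for every contractible open $D'\subset Q/I$. By Lemma~\ref{lem:local-global}(2), so is $Y_{b\times Q/I}\to Y_{\Omega\times Q/I}$.
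\end{proof}

\section{Main Theorem}\label{sec:main}

Let $\Bun_G^{\leq m}$ be the open substack where $\mu(E)\leq m$. Let $F^{\reg}(E,a)\subset F(E,a)$ consist of the Higgs fields which are regular at every point of $X$. Let $F^{\reg}_{\mathrm{top}}(E,a)$ be the space of continuous, everywhere regular sections $\varphi$ of $\ad E\otimes L$ with $\chi(\varphi)=a$.

\begin{theorem}\label{thm:main}
There is a constant $C$, depending only on $G$, such that the following statements hold for all $k,m\geq0$ with $d\geq C(k+m+g+1)$, all elliptic $a$, and all $E$ with $\mu(E)\leq m$.
\begin{enumerate}
\item The map $f\colon\cM_a\to\Bun_G$ is flat over $\Bun_G^{\leq m}$, and its non-empty fibres there are complete intersections of dimension $\delta_0=|\Phi|(d/2+1-g)$.
\item The canonical map $F(E,a)\to\hofib_E(f)$ is a $k$-equivalence.
\item The inclusion $F^{\reg}(E,a)\to F^{\reg}_{\mathrm{top}}(E,a)$ is a $k$-equivalence. Moreover, $F^{\reg}(E,a)$ is dense in $F(E,a)$, and its connected components are irreducible.
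\item For $i\geq2\delta_0-k$, the sheaf $R^if_!\Z$ is locally constant on $\Bun_G^{\leq m}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $C$ so that Assumption~\ref{ass:degree} holds. Let $\cM^\circ\subset\cM_a$ be the part lying over $\cU$ of the union of the substacks $\cS$ of codimension at most $k+1$. It is open. Its complement has codimension at least $k+2$, by Propositions~\ref{prop:slopes}(1) and~\ref{prop:transversal}. We prove the statements for all $E\in\cU$. Write $F=F(E,a)$, and let $F^\circ\subset F$ be the preimage of $\cM^\circ$.

(1) Every $\cS$ is smooth over $\Bun_G$. So one of codimension $c$ contributes to $F$ a subset of dimension at most $\delta_0-c$. By \eqref{eq:h1} and \eqref{eq:constants}, the preimage of $\Sigma$ in $F$ has dimension at most
\[
 \delta-\kappa+h^0(\ad E)=\delta_0-\kappa+h^1(\ad E)\leq\delta_0-k-2.
\]
Hence
\begin{equation}\label{eq:small}
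 \dim F\leq\delta_0,\qquad\dim(F\setminus F^\circ)\leq\delta_0-k-2.
\end{equation}
Now $F$ is defined by $\dim A$ equations in $H^0(\ad E\otimes L)$, a space of dimension at least $\delta_0+\dim A$. So it is empty or a complete intersection of dimension $\delta_0$. Flatness follows, since $\cM_a$ is Cohen--Macaulay and $\Bun_G$ is smooth.

(2) Write $\cU$ as the quotient of a smooth variety $B$ by a linear group, and put $Y=\cM^\circ\times_{\cU}B$. This is Whitney stratified, and $Y\to B$ is a submersion on each stratum. By Theorem~\ref{thm:stratum} and Lemma~\ref{lem:gluing}, $Y_b\to Y_\Omega$ is $(k+1)$-connected for every contractible open $\Omega\ni b$. So $Y\to B$ is a $k$-fibration. Since $B\to\cU$ is a principal bundle, Lemma~\ref{lem:local-global} shows that
\[
 F^\circ\longrightarrow\hofib_E(\cM^\circ\to\cU)
\]
is a $k$-equivalence.

By Lemma~\ref{lem:depth} and \eqref{eq:small}, the inclusions $F^\circ\to F$ and $\cM^\circ\to\cM_a$ are $(k+1)$-connected. The Harder--Narasimhan stratum of a bundle $E'$ has codimension $\deg\mathfrak n+(g-1)\rk\mathfrak n\geq\mu(E')-N$ in $\Bun_G$, where $\mathfrak n\subset\ad E'$ is the part of positive slope \cite[\S10]{ab}. So the complement of $\cU$ has codimension at least $k+3$, and $\cU\to\Bun_G$ is $(k+2)$-connected. Therefore $\hofib_E(\cM^\circ\to\cU)\to\hofib_E(f)$ is $(k+1)$-connected, and (2) follows.

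(3) The locus $\cM_a^{\reg}$ where $e=0$ is an open union of strata. By Proposition~\ref{prop:irregular} it is dense. It is a torsor under the stack of $J$-torsors \cite[\S4.3]{ngo}, so it is the union of the open strata. The proof of (1) then shows that $F^{\reg}$ is dense in $F$. The subset $F^{\reg}\cap F^\circ$ is smooth and dense, and by Lemma~\ref{lem:depth} it has the same $\pi_0$ as $F^{\reg}$. This gives the last assertion. The proof of (2), applied to the open strata alone, shows that
\begin{equation}\label{eq:regular}
 F^{\reg}\longrightarrow\hofib_E(\cM_a^{\reg}\to\Bun_G)
\end{equation}
is a $k$-equivalence.

We identify the target following Atiyah and Bott \cite{ab}. Let $\mathcal A$ be the affine space of operators $\bar\partial_E+\alpha$, with $\alpha\in\Omega^{0,1}(\ad E)$. It is a principal bundle for the complex gauge group over the component of $E$ in $\Bun_G$. Since $\mathcal A$ is contractible, the homotopy fibre in \eqref{eq:regular} is the space $\mathcal A_a$ of pairs $(\alpha,\varphi)$ such that $\varphi\in F^{\reg}_{\mathrm{top}}(E,a)$ is smooth and
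\[
 \bar\partial_E\varphi+[\alpha,\varphi]=0.
\]
The subspace $F^{\reg}$ is given by $\alpha=0$.

For any smooth regular $\varphi$ with $\chi(\varphi)=a$, the form $\bar\partial_E\varphi$ takes values in the kernel of $d\chi$, because $a$ is holomorphic. This kernel is the image of $\ad\varphi$, which has constant rank. So the solutions $\alpha$ form a non-empty affine space. The solution orthogonal to $\ker\ad\varphi$, for a fixed hermitian metric, depends continuously on $\varphi$. Hence $(\alpha,\varphi)\mapsto\varphi$ is a homotopy equivalence from $\mathcal A_a$ to the space of smooth sections in $F^{\reg}_{\mathrm{top}}(E,a)$. By smooth approximation for sections of a submersion, that space is weakly equivalent to $F^{\reg}_{\mathrm{top}}(E,a)$.

(4) Let $\cS$ have codimension $c\leq k+1$. It is smooth over $\cU$ of relative dimension $\delta_0-c$. By Poincar\'e duality, its direct image with compact supports in degree $2(\delta_0-c)-j$ is the sheaf of $j$-th homology groups of the fibres. By Theorem~\ref{thm:stratum}, this sheaf is locally constant for $j\leq k+1$.

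Let $\cM^\circ_c\subset\cM^\circ$ be the union of the strata of codimension at least $c$. Descending induction on $c$, using the long exact sequence of the pair $(\cM_c^\circ,\cM^\circ_{c+1})$, shows that the direct images of $\cM_c^\circ$ are locally constant in all degrees $\geq2(\delta_0-c)-k-1$. By \eqref{eq:small}, for $c=0$ they agree with $R^if_!\Z$ when $i\geq2\delta_0-k$.
\end{proof}

For vector bundles, the theorem contains an existence and connectedness result for the Hitchin map restricted to a single bundle.

\begin{corollary}\label{cor:vector}
For each $n\geq2$ there is a constant $C_n$ with the following property. Let $V$ be a vector bundle of rank $n$ with
\[
 d\geq C_n(\mu_{\max}(V)-\mu_{\min}(V)+g+1),
\]
and let $\pi\colon X_a\to X$ be any integral spectral curve of degree $n$ in the total space of $L$. Then $V$ is the direct image of a line bundle on $X_a$. The Higgs fields on $V$ with spectral curve $X_a$ form a connected complete intersection of dimension $n(n-1)(d/2+1-g)$. Its irreducible components are in bijection with the connected components of $\Prym(X_a)$, the kernel of the norm $\Jac(X_a)\to\Jac(X)$.
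\end{corollary}

\begin{proof}
After subtracting a scalar we may assume that the trace is zero. Apply Theorem~\ref{thm:main} with $G=\mathrm{PGL}_n$ and $k=0$. The map $\Bun_{\mathrm{GL}_n}\to\Bun_G$ is a torsor under the Picard stack of $X$, so pulling back along it does not change homotopy fibres. By \cite[Proposition~3.6]{bnr}, the pull-back of $\cM_a$ is the stack of torsion-free sheaves of rank one on $X_a$, and that of $\cM_a^{\reg}$ is the stack of line bundles. In each degree both are non-empty and connected \cite{aik}. So $F^{\reg}$ is non-empty, by \eqref{eq:regular}.

The determinant identifies the fundamental group of a component of $\Bun_{\mathrm{GL}_n}$ with $\pi_1(\Jac(X))=H_1(X,\Z)$. Hence $\pi_0(F^{\reg})$ is in bijection with the cokernel of the norm on fundamental groups, which is $\pi_0(\Prym(X_a))$.

In the same way, the Abel map of $X_a$ shows that $F$ is connected provided that $H_1(X_a,\Z)\to H_1(X,\Z)$ is surjective. This is so because the pull-back of $X_a$ to a connected finite \'etale cover of $X$ is connected: the direct image of its structure sheaf is the pull-back of $\bigoplus_{i=0}^{n-1}L^{-i}$, which has only constant sections.
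\end{proof}

The next statement is the sheaf-theoretic counterpart of a power saving for the sum over $\cM_a$ of a compactly supported function of mean zero on $\Bun_G$. The trivial bound would give vanishing only for $i>2\delta$.

\begin{corollary}\label{cor:periods}
Let $G$ be simply connected and let $d\geq C(k+m+g+1)$. Let $\mathcal F$ be a bounded constructible complex of $\Q$-vector spaces on $\Bun_G$, in degrees $\leq0$, whose stalks vanish outside $\Bun_G^{\leq m}$. If $H^*_c(\Bun_G,\mathcal F)=0$, then for every elliptic $a$
\[
 H^i(\cM_a,f^*\mathcal F)=0\qquad\text{for all }i\geq2\delta-k.
\]
\end{corollary}

\begin{proof}
As $\cM_a$ is proper, this cohomology equals $H^*_c(\cU,\mathcal F\otimes Rf_!\Q)$. The stack $\Bun_G$ is connected and simply connected, and hence so is $\cU$. So the sheaves $R^jf_!\Q$ with $j\geq2\delta_0-k$ are constant on $\cU$, and they contribute nothing. The others contribute only in degrees less than $2\delta_0-k+2\dim\cU=2\delta-k$.
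\end{proof}

\begin{remark}\label{rem:sharp}
We end with two comments on the hypotheses, both for $G=\mathrm{SL}_2$.

First, the range cannot be better than linear in $d$. Let $X=\PP^1$, let $E$ be trivial and let the spectral curve be smooth. The rational cohomology of $\Bun_G$ is polynomial on classes of degrees $2$ and $4$. So the homotopy fibre of $f$ has a rational model which is an exterior algebra on $2\delta+1$ generators of degree $1$ and one generator of degree $3$. Its cohomology is non-zero in the top degree $2\delta+4=2d+2$. On the other hand $F(E,a)$ is affine of dimension $d+2$, and has no cohomology in that degree.

Second, ellipticity cannot simply be dropped. Suppose that the spectral curve has two irreducible components, which is the second case studied in \cite{go}. Then $\cM_a^{\reg}$ has infinitely many connected components, distinguished by the degree of an eigenbundle. As $\Bun_G$ is simply connected, so has $F^{\reg}_{\mathrm{top}}(E,a)$, whereas $F^{\reg}(E,a)$ is of finite type. Thus statement (3) of Theorem~\ref{thm:main} fails even for $k=0$.
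\end{remark}

\end{document}
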